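\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\aff}{aff}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}

\theoremstyle{remark}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\title{On holes in Penrose tilings:\\ a proof of Conway's decapod conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove the conjecture of Conway, reported by Gardner in 1977, that every
hole in a Penrose tiling can be turned into a decapod by changing finitely
many tiles. We derive it from a classification of holes in all quadratic
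cut-and-project tilings with local rules. The same classification shows
that icosahedral tilings of space have no analogue of decapods. We also
show that in every family with local rules and an inflation all holes can
be shrunk to a bounded size.
\end{abstract}

\section{Introduction}

Take a rhombus with angles $72^\circ$ and $108^\circ$, divide its long
diagonal in the golden ratio, and join the division point to the two obtuse
corners. The two pieces are Penrose's \emph{kite} and \emph{dart}. A set of
kites and darts with disjoint interiors is a \emph{legal arrangement} if
neighboring tiles meet along full edges and obey Penrose's matching rule
\cite[Section 10.3]{GS}. A \emph{Penrose tiling} is a legal arrangement that
covers the plane.

A legal arrangement may cover everything except a bounded region, a
\emph{hole}, which cannot be filled. Conway found the following examples
(see \cite{gardner} and \cite[Section 10.5]{GS}). One of the Penrose tilings,
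the \emph{cartwheel}, contains ten half-infinite strips of bounded width,
called \emph{spokes}, which leave its center in ten directions. Any set of
spokes can be turned over. This changes infinitely many tiles in each turned
spoke, and the spokes still fit their surroundings. Only a small polygon in
the center is left uncovered. We call the resulting $2^{10}$ legal
arrangements \emph{Conway's arrangements}. The uncovered polygons are the
\emph{decapods}. Up to congruence there are 62 of them, and only one, called
Batman, can be legally tiled.

Conway conjectured that nothing else can happen \cite{gardner}:
\begin{quote}
{\em Whatever the size and shape of a hole, one can remove and add finitely
many tiles so that the hole becomes a decapod.}
\end{quote}
Gardner reports that Conway had not completed a proof, and to our knowledge
none has appeared since. De Bruijn \cite{dB} described all Penrose tilings
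without holes. Decapods were later studied as seeds for the local growth of
quasicrystals by Onoda, Steinhardt, DiVincenzo and Socolar \cite{OSDS}, and
defective seeds in space were studied in \cite{HSS}. Those papers start from
particular defects, whereas the conjecture is about all defects.

Holes were also considered for other tiles. Durand, Romashchenko and Shen
\cite{DRS} designed aperiodic tile sets in which every hole can be patched,
and used them to correct random errors (see also \cite{GaS}). Durand, Shen
and Vereshchagin \cite{DSV} exhibited a hole in an Ammann A2 tiling that
cannot be patched.

We prove Conway's conjecture (Theorem~\ref{th-conway}). Moreover, for a hole
of radius $D$ it is enough to change tiles within distance $O(D)$, and this
order cannot be improved. The proof shows that, up to finitely many tiles,
a legal arrangement with a hole is
\begin{itemize}
\item a Penrose tiling, or
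\item a union of halves of two Penrose tilings that differ only along a line,
or
\item one of Conway's arrangements.
\end{itemize}
This is a special case of Theorem~\ref{th-structure}, which classifies holes
in all quadratic cut-and-project families with local rules, in every
dimension $d\ge2$. For $d\ge3$ the answer is different: under a symmetry
condition, which holds in the icosahedral case, every hole can be patched
(Theorem~\ref{th-space}). Finally, a weaker form of Conway's conjecture
needs no cut-and-project structure. In every family with local rules and an
inflation, all holes can be shrunk to one bounded size
(Theorem~\ref{th-shrink}).

We use two ideas. The first is to record the \emph{shadow} of a
tiling on a line and to reconstruct the tiling from it. The term is from \cite{DSV},
which has a similar reconstruction for a line that
separates two infinite supertiles. Here we take shadows on a countable family
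of lines (hyperplanes, if $d\ge3$). A shadow cannot change along a line until
the line enters the hole. So it can be read near infinity, where the hole has
no influence. The second idea, taken from \cite{DSV}, is that composition shrinks a hole, while a
defect may reproduce itself under substitution. In \cite{DSV} this gives one
example. We show that every hole leads to such a self-reproducing defect,
which proves Theorem~\ref{th-shrink}.

Our lines are an arithmetic version of Conway worms and Ammann bars
\cite[Sections 10.5, 10.6]{GS}. Passing information along them is a classical
way to establish local rules for tilings without holes \cite{katz,levitov}.

Section~\ref{sd} contains definitions, Section~\ref{sr} the statements, and
Section~\ref{sp} the proofs of the theorems. Auxiliary statements are proved
in the Appendix.

\section{Definitions}\label{sd}

Throughout, $d\ge2$ and $B(x,r)$ is the closed ball in $\R^d$ with center $x$
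and radius $r$. Coordinates need not be orthonormal.

\begin{definition}
A \emph{configuration} is a subset of $\R^d\times I$, where $I$ is a finite set
of colors. We view it as a set of colored points. A \emph{family} is a
non-empty translation invariant set $\Omega$ of configurations such that
\begin{itemize}
\item for some $b$, every $T\in\Omega$ has a point in every ball of radius $b$;
\item for each $r$, only finitely many vectors of length at most $r$ join two
points of a member of $\Omega$.
\end{itemize}
\end{definition}

A set of tiles is encoded by marking a point in each tile and coloring it by
the translation class of the tile. The Penrose tilings whose edges have five
fixed directions form the \emph{Penrose family}.

\begin{definition}
A configuration $X$ is \emph{$r$-correct at $x$} if it coincides on $B(x,r)$
with a member of $\Omega$. The family has \emph{local rules} if, for some
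$r_0\ge2b$, it contains every configuration that is $r_0$-correct at all
points. We fix such an $r_0$.
\end{definition}

The Penrose family has local rules. For it we take $r_0$ larger than twice the
diameter of a tile.

\begin{definition}
A configuration \emph{has a hole in} a compact set $K$ if it is $r_0$-correct
at all points outside $K$. Nothing is assumed inside $K$. Two configurations
are \emph{equivalent} if they coincide outside a bounded set. A hole
\emph{can be patched} if the configuration is equivalent to a member of
$\Omega$.
\end{definition}

\begin{definition}
A map $\Phi$ between families is \emph{local}, with radius $a$, if it commutes
with translations and the colors of $\Phi T$ at $x$ depend only on the
restriction of $T$ to $B(x,a)$. A \emph{local equivalence} (mutual local
derivability in \cite{BG}) is a local bijection whose inverse is local.
The family $\Omega$ \emph{has an inflation} if it is locally equivalent to
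$A\Omega$ for some linear similarity $A$ with ratio $\lambda>1$.
\end{definition}

Let $\F$ be a real quadratic field. For $x\in\F^d$ let $x^*$ be the vector of
Galois conjugates of the coordinates of $x$. We regard $x$ as a point of the
\emph{physical space} $\R^d$ and $x^*$ as a point of another copy of $\R^d$, the
\emph{internal space}. Let $\Gamma\subset\F^d$ be a subgroup isomorphic to
$\Z^{2d}$. Let $W_i$, $i\in I$, be $d$-dimensional convex polytopes in the
internal space, with vertices in $\F^d$.

\begin{definition}
A \emph{wall} is a hyperplane $x^*+\aff G$, where $x\in\Gamma$ and $G$ is a
facet of some $W_i$. Its \emph{sides} are the two open half-spaces it bounds.
A wall $H$ has an equation with coefficients in $\F$. The conjugate equation
defines a hyperplane $H^*$ of the physical space, the \emph{track} of $H$.
A point of the internal space is \emph{generic} if it lies on no wall.
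\end{definition}

Walls have finitely many directions, so each point lies on finitely many
walls. Two walls are parallel iff their tracks are. The track of $x^*+H$ is
$x+H^*$.

\begin{definition}\label{d-quadratic}
For a generic $\gamma$ let
$$
M(\gamma)=\{(x,i)\in\Gamma\times I\mid \gamma\in x^*+W_i\}.
$$
The \emph{model family} consists of all configurations that coincide on each
ball with a translate of some $M(\gamma)$. A family is \emph{quadratic} if it
is the image of a model family under a local equivalence $\Phi$. In this case
we write $P(\gamma)=\Phi M(\gamma)$. This notation always assumes that
$\gamma$ is generic.
\end{definition}

Note that $P(\gamma)+t=P(\gamma+t^*)$ for $t\in\Gamma$.

\section{Results}\label{sr}

All constants below, including those in $O(\cdot)$, depend only on the family.

\subsection{The structure of configurations with a hole}

Fix a quadratic family with local rules. A configuration with a hole is
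\emph{aligned} if, for each $r$, it coincides with some $P(\gamma)$ on every
ball of radius $r$ that is far enough from the origin. Here $\gamma$ may
depend on the ball. We say that a track has two \emph{ends} if $d=2$, and one
end if $d\ge3$.

\begin{definition}
A \emph{signature} consists of a point $\gamma$ of the internal space and a
choice of a side of $H$ for every wall $H\ni\gamma$ and every end of $H^*$.
It is \emph{trivial} if all chosen sides have a common point (in particular,
if $\gamma$ is generic). For $d=2$ all signatures are called
\emph{admissible}. For $d\ge3$ a signature is \emph{admissible} if, for each
vector $u\ne0$, the sides chosen for the tracks parallel to $u$ have a common
point.
\end{definition}

\begin{theorem}\label{th-structure}
In a quadratic family with local rules, every configuration with a hole has
an aligned translate. One can assign signatures to aligned configurations so
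that the following holds.\\
(a) Two aligned configurations are equivalent iff they have the same
signature. In that case, if both have a hole in a convex set $K$, they
coincide outside the $C$-neighborhood of $K$, where $C$ is a constant.\\
(b) A signature occurs iff it is admissible.\\
(c) A hole can be patched iff the signature is trivial.
\end{theorem}

\begin{corollary}\label{c-plane}
If $d=2$ and $\gamma$ lies on $m$ walls, then exactly $4^m$ equivalence classes
have the point $\gamma$ in their signature. Every planar quadratic family
with local rules has a hole that cannot be patched.
\end{corollary}
\begin{proof}
There are $2m$ ends, with two choices for each. Choosing different sides for
the two ends of one track gives a non-trivial signature.
\end{proof}

\subsection{Every Penrose hole reduces to a decapod}

\begin{theorem}\label{th-conway}
There is a constant $C$ with the following property. Let $X$ be a legal
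arrangement of kites and darts that covers the plane outside a disc
$B(o,D)$, $D\ge1$. Then some legal arrangement coincides with $X$ outside
$B(o,CD)$ and covers either the whole plane or exactly the complement of one
decapod.
\end{theorem}

Every Penrose tiling contains a copy of every finite part of the cartwheel
\cite[Section 10.5]{GS}. So in the first case we may remove a copy of Batman
and again obtain a decapod. Thus Conway's conjecture is true. The uncovered
set need not be connected, so any finite number of holes can be reduced to
a single decapod.

Apart from the description of Conway's arrangements in the Introduction, the
proof uses only the following form of de Bruijn's results.

\begin{proposition}[\cite{dB}]\label{p-penrose}
The Penrose family is quadratic. Its walls are the lines of five directions
through the points of $\Gamma^*$. The common point of any two non-parallel
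walls belongs to $\Gamma^*$.
\end{proposition}

\subsection{Patching holes in space}

Call a quadratic family a \emph{mirror family} if, for some Euclidean structure
on the internal space, the reflection in each wall maps walls to walls.

\begin{theorem}\label{th-space}
Let $d\ge3$ and let $\Omega$ be a mirror family with local rules. Every
configuration with a hole in a convex set $K$ coincides with a member of
$\Omega$ outside the $C$-neighborhood of $K$, where $C$ is a constant.
\end{theorem}

\begin{example}
Let $\pm e_1,\dots,\pm e_6\in\Q(\sqrt5)^3$ be the vertices of a regular
icosahedron. Let $\Gamma$ be the group they generate and let
$W=\sum_j[0,1]e_j^*$. This model family consists of the vertex sets of the
icosahedral tilings by two rhombohedra, the ``three-dimensional Penrose
tilings''. For their local rules see \cite{katz,levitov}. The vectors
$\pm e_j^*$ also form a regular icosahedron, and the walls are the
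$\Gamma^*$-translates of its 15 mirror planes. Its symmetries preserve
$\Gamma^*$, so this is a mirror family.
\end{example}

\subsection{Shrinking holes by inflation}

\begin{theorem}\label{th-shrink}
Let $\Omega$ be a family with local rules and an inflation. There are
constants $C,R$ such that every configuration with a hole in $B(0,D)$,
$D\ge1$, coincides outside $B(0,CD)$ with a configuration that has a hole in a
ball of radius $R$.
\end{theorem}

By Lemma~\ref{l-compact}(a) below, the rim of a hole of radius $R$ has finitely
many forms. So each such family has its own finite list of ``decapods''.
Non-periodic self-similar tilings in the sense of Solomyak \cite{S} have an
inflation, by his unique composition theorem. Thus Theorem~\ref{th-shrink}
applies to all of them that have local rules.

\section{Proofs of theorems}\label{sp}

We need three lemmas. The first one is a standard compactness argument.

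\begin{lemma}\label{l-compact}
Let $\Omega$ have local rules.
(a) Let $U$ be compact and connected. The configurations that are
$r_0$-correct at all points of $U$ have finitely many restrictions to $U$, up
to translation.
(b) For every $r$ there is $r^+$ such that a configuration that is
$r_0$-correct at all points of $B(x,r^+)$ is $r$-correct at $x$.
\end{lemma}

The other two concern quadratic families. For each direction of walls we fix a
linear form $\ell$ over $\F$ and write these walls as $\{\ell=h\}$.

\begin{lemma}\label{l-walls}
(a) Let $V$ be an $\F$-subspace of $\F^d$ and let $\eps>0$. There is $m$ such
that for all $q$ in the real span of $V$ and all $\eta$ in the real span of
$V^*$ some $x\in\Gamma\cap V$ satisfies $|x-q|\le m$ and $|x^*-\eta|<\eps$.\\
(b) For every $\ell$ and $\eps>0$ there is $m$ such that for every point $p$
each interval of length $\eps$ contains an $h$ for which $\{\ell=h\}$ is a wall
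whose track meets $B(p,m)$.\\
(c) The walls whose tracks meet a given bounded set form a locally finite
collection.
\end{lemma}

\begin{lemma}\label{l-local}
There is a constant $c>0$ such that for all generic $\gamma,\delta$, all $p$ and
all $r\ge0$ the following holds.\\
(a) If no wall whose track meets $B(p,r+c)$ separates $\gamma$ from $\delta$,
then $P(\gamma)=P(\delta)$ on $B(p,r)$.\\
(b) If $P(\gamma)=P(\delta)$ on $B(p,c)$, then no wall whose track contains $p$
separates $\gamma$ from $\delta$.\\
(c) If $P(\gamma)+t=P(\delta)$ on $B(p,c)$, then $t\in\Gamma$.
\end{lemma}

Comparisons of this kind between patterns and hyperplane arrangements are
familiar from the study of complexity, see \cite{julien}.

We will also glue configurations. Suppose that two of them coincide on a
spherical shell of width greater than $2r_0$. Use the first one inside the
shell and the second one outside it. On each ball of radius $r_0$ the result
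equals one of the two, so gluing creates no new errors.

Theorems~\ref{th-conway} and~\ref{th-space} rely on
Theorem~\ref{th-structure}. Theorem~\ref{th-shrink} relies only on
Lemma~\ref{l-compact}.

\subsection{The proof of Theorem~\ref{th-structure}}

Let $X$ have a hole in a compact convex set $K$. Put $\rho=2c+r_0$ and let $K^+$
be the closed $\rho^+$-neighborhood of $K$. By Lemma~\ref{l-compact}(b), $X$ is
$\rho$-correct at every point outside $K^+$, and for each $r$ it is $r$-correct
outside a bounded set.

For $p\notin K^+$ we have $X=P(\gamma)+t$ on $B(p,\rho)$, for some $\gamma$ and
$t$. By Lemma~\ref{l-local}(c) the coset $t+\Gamma$ is determined by $p$ and is a
locally constant function of $p$. The complement of $K^+$ is connected, so this
coset is constant. Translate $X$ so that it becomes $\Gamma$. Then $X$ coincides
with some $P(\gamma)$ on every ball of radius at least $\rho$, centered outside
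$K^+$, on which it is correct. In particular $X$ is aligned. From now on we
consider only aligned configurations.

Let $H$ be a wall and let $q\in H^*\setminus K^+$. By Lemma~\ref{l-local}(b), all
$\delta$ with $P(\delta)=X$ on $B(q,c)$ lie on the same side of $H$. Denote this
side by $s_H(q)$. We call the function $s_H$ the \emph{shadow} of $X$ on the
track $H^*$.

Since $\rho>c$, one $\delta$ serves all points near $q$. Hence the shadow is
locally constant. As $K^+$ is convex, the set $H^*\setminus K^+$ is a line or a
pair of rays if $d=2$, and it is connected if $d\ge3$. Therefore \emph{the
shadow has a value at each end of the track, and it takes no other values}.

\begin{claim}\label{cl-reconstruct}
Let $X$ and $Y$ have a hole in $K$, and let $B(p,c)$ be disjoint from $K^+$. If
all shadows of $X$ and $Y$ coincide within $B(p,c)$, then $X$ and $Y$ have the
same colors at $p$.
\end{claim}
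\begin{proof}
On $B(p,\rho)$ we have $X=P(\gamma)$ and $Y=P(\delta)$ for some $\gamma,\delta$.
If $q\in H^*\cap B(p,c)$, then $B(q,c)\subset B(p,\rho)$, so both $\gamma$ and
$\delta$ lie in $s_H(q)$. Apply Lemma~\ref{l-local}(a) with $r=0$.
\end{proof}

Choose points $p_m$ and generic $\gamma_m$ so that the ball $B(p_m,m+c)$ is
disjoint from $K^+$ and $X=P(\gamma_m)$ on it.

\begin{claim}\label{cl-limit}
There is a unique point $\gamma$ that lies in the closure of every side
$s_H(q)$. It is the limit of $\gamma_m$, for every choice of $p_m$ and
$\gamma_m$.
\end{claim}
\begin{proof}
Consider the walls $\{\ell=h\}$ of one direction, and a vector $u\ne0$ parallel
to their tracks. Let $s_h$ be the value of the shadow at the end of the
track that is reached by moving in the direction $u$.

Take two of these walls, with $h<h'$, and points $q,q'$ on their tracks. For
large $\tau$ the configuration $X$ coincides with a single $P(\delta)$ on a ball
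containing both $B(q+\tau u,c)$ and $B(q'+\tau u,c)$. Then
$\delta\in s_h\cap s_{h'}$. So it is impossible that $s_h=\{\ell<h\}$ and
$s_{h'}=\{\ell>h'\}$. Hence there is a threshold $\theta\in[-\infty,\infty]$
such that
$$
s_h=\{\ell>h\}\ \text{ for } h<\theta,\qquad
s_h=\{\ell<h\}\ \text{ for } h>\theta .
$$
If a track misses $K^+$, then the shadow is constant on it and $s_h$ does not
depend on $u$. By Lemma~\ref{l-walls}(b) such values of $h$ are dense in $\R$.
So the threshold does not depend on $u$ either. We denote it by
$\theta_\ell$.

Fix $\eps>0$ and let $m$ be large. By Lemma~\ref{l-walls}(b) there are walls
$\{\ell=h\}$ and $\{\ell=h'\}$ whose tracks meet $B(p_m,m)$, with
$$
\ell(\gamma_m)-\eps<h<\ell(\gamma_m)<h'<\ell(\gamma_m)+\eps .
$$
Within $B(p_m,m)$ the shadows on these tracks are the sides containing
$\gamma_m$. These values are also taken at ends of the tracks, so
$h\le\theta_\ell\le h'$. Thus $\theta_\ell$ is finite and
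$\ell(\gamma_m)\to\theta_\ell$.

The forms $\ell$ span the dual space, because the polytopes $W_i$ are bounded.
Hence $\gamma_m$ converges to a point $\gamma$ with $\ell(\gamma)=\theta_\ell$ for
all $\ell$. A point lies in the closures of all sides $s_H(q)$ iff it satisfies
these equations.
\end{proof}

The \emph{signature of $X$} consists of this point $\gamma$ and the values of
$s_H$ at the ends of $H^*$, for the walls $H\ni\gamma$. It depends only on the
part of $X$ outside an arbitrarily large ball. So it does not depend on $K$,
and equivalent configurations have the same signature.

\medskip
(a) The signature determines all shadows, since for $H\not\ni\gamma$ the shadow
is everywhere the side containing $\gamma$. By Claim~\ref{cl-reconstruct}, two
configurations with a hole in $K$ and the same signature coincide outside the
$(\rho^++c)$-neighborhood of $K$. Any two holes lie in a common convex set, so
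this proves (a).

\medskip
(b) Let $d\ge3$ and $u\ne0$. Choose a point on each track parallel to $u$ whose
wall contains $\gamma$, and move all these points far in the direction $u$. As
in Claim~\ref{cl-limit}, we get one $\delta$ that lies in all the chosen sides.
So the signature of $X$ is admissible.

Conversely, let $d\ge2$ and take an admissible signature with point $\gamma$.
For a point $p$ consider the walls through $\gamma$ whose tracks meet
$B(p,\rho+c)$. If $|p|$ is large, then these tracks are parallel to a common
non-zero vector. Indeed, if several hyperplanes have no such vector, the
points within distance $\rho+c$ of all of them form a bounded set. For $d=2$
this leaves at most one track, and we use the side chosen for the end near
which $p$ lies. In all cases the sides chosen for these walls have a common
point. Their intersection is an open cone with apex $\gamma$ (the whole space
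if there are no such walls).

Take a generic $\gamma_p$ in this cone and close to $\gamma$. By
Lemma~\ref{l-walls}(c) we may assume that $\gamma_p$ and $\gamma$ are on the same
side of every wall that misses $\gamma$ and whose track meets $B(p,\rho+c)$. By
Lemma~\ref{l-local}(a) with $r=0$, the restrictions of $P(\gamma_p)$ to the balls
$B(p,\rho)$ agree at all common points. Their union over all large $|p|$ is an
aligned configuration with a hole. Far from the origin its shadows are those
prescribed by the given signature, so it has that signature.

\medskip
(c) Suppose that $X$ is equivalent to $T\in\Omega$. On an arbitrarily large ball
around the origin $T$ coincides with some $P(\delta)$. If the ball is large
enough, then $\delta$ lies in all sides chosen in the signature. So the
signature is trivial.

Conversely, given a trivial signature, let generic points $\delta_m$ tend to
$\gamma$ inside the intersection of the chosen sides. By
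Lemmas~\ref{l-walls}(c) and~\ref{l-local}(a) the sequence $P(\delta_m)$ is
eventually constant on every ball. Its limit belongs to $\Omega$ and has the
given signature. By (a) it is equivalent to $X$.
Theorem~\ref{th-structure} is proved.

\subsection{The proof of Theorem~\ref{th-conway}}

The tiles that meet the exterior of $B(o,D)$ are connected through common
edges. After a rotation we may assume that their edges have the five standard
directions. A tile can be attached to an edge in finitely many ways. So the
diagonal argument of Lemma~\ref{l-compact}(b) shows that a legal arrangement
covering a large enough disc is $r_0$-correct at its center. Increasing $D$ by
a constant and translating, we may assume that $X$ has a hole in $K=B(o,D)$
and is aligned.

\begin{claim}\label{cl-conway}
After a common translation, Conway's arrangements are aligned and realize all
signatures with $\gamma=0$.
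\end{claim}
\begin{proof}
They coincide with each other in the sectors between the spokes, which contain
arbitrarily large discs. So one translation aligns them all, and by
Claim~\ref{cl-limit} their signatures have the same point $\gamma$. They are
pairwise inequivalent, and there are $4^5$ of them. By
Corollary~\ref{c-plane} the point $\gamma$ lies on five walls, and all signatures
with this point are realized. By Proposition~\ref{p-penrose} we have
$\gamma=t^*$ for some $t\in\Gamma$. Translate by $-t$.
\end{proof}

We keep Conway's arrangements in this position. Next we place a decapod on a
single track. Let $H$ be a wall through $0$ and let $u$ be a unit vector along
its track. Let $\gamma'\in H$ lie on no other wall. By
Theorem~\ref{th-structure} there are Penrose tilings $T_+$ and $T_-$ whose
signatures consist of $\gamma'$ and one or the other side of $H$ (the labels
may be assigned in either order). They are limits of $P(\delta)$ as
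$\delta\to\gamma'$ from these sides. By Lemma~\ref{l-local}(a) they coincide
outside the $c$-neighborhood of $H^*$.

Let $T_+|T_-$ be equal to $T_+$ on the half-plane $\langle x,u\rangle\ge0$ and to
$T_-$ on the rest of the plane. A disc that misses $B(0,c)$ meets the
$c$-neighborhood of $H^*$ in at most one of the two halves. On such a disc
$T_+|T_-$ equals $T_+$ or $T_-$. So $T_+|T_-$ is aligned and has a hole in
$B(0,c+r_0)$. Its signature consists of $\gamma'$ and different sides at the two
ends of $H^*$.

\begin{claim}\label{cl-single}
There are constants $R\ge c+r_0$ and $\eps>0$ with the following property. If
$|\gamma'|<\eps$, then $T_+|T_-$ can be changed inside $B(0,R)$ into a legal
arrangement that covers exactly the complement of a decapod.
\end{claim}
\begin{proof}
The five walls through $0$ cut the internal plane into ten sectors, and
$\gamma'$ lies on the common boundary ray of two of them. These two sectors
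define two trivial signatures with point $0$. Let $S_+,S_-$ be the
corresponding Penrose tilings, where $S_\pm$ has the same side of $H$ as
$T_\pm$. Only $H$ separates the two sectors. So, as above, $S_+|S_-$ has a hole
in $B(0,c+r_0)$, and the point of its signature is $0$. By
Claim~\ref{cl-conway} and Theorem~\ref{th-structure}(a) it coincides with one of
Conway's arrangements, $Z$, outside a disc $B(0,R_1)$. Here $R_1$ is a constant,
which we take so large that this disc contains $B(0,c+r_0)$ and the decapod.

Let $R=R_1+3r_0$. By Lemma~\ref{l-walls}(c) we can choose $\eps$ so that every
wall that meets $B(0,\eps)$ and whose track meets $B(0,R+c)$ passes through
$0$. Then Lemma~\ref{l-local}(a) gives $T_\pm=S_\pm$ on $B(0,R)$. Thus $T_+|T_-$
coincides with $Z$ on the annulus $R_1<|x|\le R$, and we can glue in $Z$.
\end{proof}

Now let $\gamma$ be the point of the signature of $X$. Call the tracks of the
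walls through $\gamma$ \emph{singular}. Call a singular track \emph{broken} if
the shadow takes different values at its ends. A broken track meets $K^+$. Let
$L>\rho^+$ be a constant, to be chosen in Case~3, and let $K_L=B(o,D+L)$.

\medskip
\emph{Case 1: at least two singular tracks meet $K_L$.}
By Proposition~\ref{p-penrose} we have $\gamma\in\Gamma^*$. Translating $X$ by an
element of $\Gamma$, we may assume that $\gamma=0$. The singular tracks are then
five fixed lines through the origin. Two of them meet $K_L$, so $|o|=O(D)$. By
Claim~\ref{cl-conway}, $X$ has the same signature as one of Conway's
arrangements. Both have a hole in a disc with center $o$ and radius $O(D)$, and
Theorem~\ref{th-structure}(a) gives the result.

\medskip
\emph{Case 2: at most one singular track meets $K_L$, and none is broken.}
Then the signature is trivial. This is clear if there is at most one singular
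track. Otherwise $\gamma=t^*$ with $t\in\Gamma$, and all five singular tracks pass
through $t$. Hence $t\notin K_L$, so $X=P(\delta)$ on $B(t,c)$ for some $\delta$.
This $\delta$ lies in all the chosen sides. By
Theorem~\ref{th-structure}(c) and (a), $X$ coincides with a Penrose tiling outside
$B(o,D+O(1))$.

\medskip
\emph{Case 3: exactly one singular track $H^*$ meets $K_L$, and it is broken.}
The wall $H$ contains a point of $\Gamma^*$. Apply Lemma~\ref{l-walls}(a) to the
direction of $H^*$. We get $t\in\Gamma\cap H^*$ within a constant distance of
$K^+$ such that $|t^*-\gamma|<\eps$, where $\eps$ is from
Claim~\ref{cl-single}. After the translation by $-t$ we have $0\in H$ and
$|\gamma|<\eps$. The disc $K_1=B(o,D+C_1)$ contains $B(0,R)$, for a constant $C_1$
that does not depend on $L$. We put $L=C_1+\rho^++2c+3r_0$.

Choose a point $\gamma'\in H$ with $|\gamma'|<\eps$ that lies on no other wall.
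Among the walls whose tracks meet $K_L$, only $H$ contains $\gamma$. By
Lemma~\ref{l-walls}(c) we can take $\gamma'$ so close to $\gamma$ that the two
points are on the same side of each of the others. Form $T_+|T_-$ for
$\gamma'$, assigning the labels so that its shadow at the ends of $H^*$ agrees
with that of $X$.

Both $X$ and $T_+|T_-$ have a hole in $K_1$, and all their shadows coincide
within $K_L\setminus K_1^+$. By Claim~\ref{cl-reconstruct} they coincide on the
annulus
$$
D+C_1+\rho^++c<|x-o|\le D+L-c ,
$$
whose width is $3r_0$. Glue $T_+|T_-$ into $X$ along this annulus and apply
Claim~\ref{cl-single}. Theorem~\ref{th-conway} is proved.

\begin{remark}
By Proposition~\ref{p-penrose} the point $\gamma$ lies on $0$, $1$ or $5$ walls.
In the first case $X$ is equivalent to a Penrose tiling. In the second it is
equivalent to a Penrose tiling or to a translate of some $T_+|T_-$. In the
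third it is equivalent to a translate of one of Conway's arrangements. This
is the list given in the Introduction.
\end{remark}

\begin{remark}
The radius $CD$ cannot be replaced by $D+o(D)$. In the cartwheel, turn over two
adjacent spokes beyond distance $\tau$ from the center. The two resulting holes
fit in a disc of radius $\tau\sin18^\circ+O(1)$ whose center is at distance
$\tau\cos18^\circ$ from the center of the cartwheel. Two tracks are broken. In
an equivalent arrangement the decapod must be close to both of them, and hence
close to the center of the cartwheel.
\end{remark}

\subsection{The proof of Theorem~\ref{th-space}}

We use the following form of the known characterization of inversion sets in
finite reflection groups (cf.~\cite{papi}).

\begin{lemma}\label{l-roots}
Consider a finite set of hyperplanes through a point that is invariant under
the reflection in each of them. Choose a side of each hyperplane. If the chosen
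sides have a common point for any three hyperplanes with coplanar normals,
then all the chosen sides have a common point.
\end{lemma}

Align the given configuration and consider its signature, with point $\gamma$.
The reflection in a wall through $\gamma$ permutes the walls through $\gamma$.
Take three of them with coplanar normals. Their linear forms are dependent over
$\F$, and so are the conjugate forms. Since $d\ge3$, the three tracks are
parallel to a common non-zero vector. The signature is admissible, so the three
chosen sides have a common point. By Lemma~\ref{l-roots} the signature is
trivial. It remains to apply Theorem~\ref{th-structure}(c) and (a).

\subsection{The proof of Theorem~\ref{th-shrink}}

Let $\Phi\colon\Omega\to A\Omega$ be a local equivalence, and let $a$ be a radius
for both $\Phi$ and $\Phi^{-1}$. Extend both maps to all configurations: apply
the local rule at the points where the configuration is $a$-correct, and put no
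colors elsewhere. Define \emph{composition} and \emph{substitution} by
$$
\kappa X=A^{-1}\Phi X,\qquad \sigma X=\Phi^{-1}(AX).
$$
Then $\sigma(X+v)=\sigma X+Av$. Put $a'=a/(\lambda-1)$. By
Lemma~\ref{l-compact}(b), increasing $r_0$ enlarges holes only by a constant. So
we may assume that $r_0\ge\max(2a,a')$. Put $e=(\lambda r_0+a)^+$, and let
$S(\alpha,\beta)$ denote the shell $\alpha\le|x|\le\beta$, where $\beta=\infty$ is
allowed. The definitions give three facts.

\smallskip\noindent
\emph{Fact 1.} If $X$ has a hole in $B(x,r)$, then $\sigma X$ has a hole in
$B(Ax,\lambda r)$. (Indeed, $\lambda r_0-a\ge r_0$.)

\noindent
\emph{Fact 2.} If $X$ has a hole in $B(0,r)$, then $\kappa X$ has a hole in
$B(0,(r+e)/\lambda)$, and $\sigma\kappa X=X$ outside $B(0,r)$.

\noindent
\emph{Fact 3.} If $X=Y$ on $S(\alpha,\beta)$, then $\sigma X=\sigma Y$ on
$S(\lambda\alpha+a,\lambda\beta-a)$. Hence $\sigma^kX=\sigma^kY$ on
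$S(\lambda^k(\alpha+a'),\lambda^k(\beta-a'))$.

\smallskip
Let $X$ have a hole in $B(0,D)$, and let $X_n=\kappa^nX$. By Fact~2, $X_n$ has a
hole in the ball of radius $D\lambda^{-n}+e/(\lambda-1)$ around the origin. For
$n\ge n_0=\lceil\log_\lambda D\rceil$ this radius is at most
$D_0=1+e/(\lambda-1)$. Put $\alpha=D_0+a'+2$. Facts~2 and~3 give
\begin{equation}\label{eq-back}
\sigma^kX_n=X_{n-k}\ \text{ outside } B(0,\lambda^k\alpha),
\qquad n\ge n_0,\ 0\le k\le n.
\end{equation}
Let $\alpha_1=\alpha+a'+1$. Choose a constant $\beta$ so large that
$\beta_1=\beta-a'-1$ satisfies $\beta_1>\alpha_1+2r_0$ and
$\lambda\beta_1\ge\beta$.

We first find a repetition. By Lemma~\ref{l-compact}(a), the configurations
$X_n$ with $n\ge n_0$ have a bounded number of restrictions to
$S(\alpha-1,\beta+1)$, up to translation. The translations are bounded as well.
So, by the pigeonhole principle, there is a constant $N$ such that
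$$
X_n=X_{n+k}+v\ \text{ on } S(\alpha,\beta)
$$
for some $n_0\le n<n+k\le n_0+N$ and some $|v|\le1$. Let $w=A^kv$, so that
$|w|\le\lambda^k$. By Fact~3 and~\eqref{eq-back}, every configuration $Y$ that
equals $X_n$ on $S(\alpha,\beta)$ satisfies
\begin{equation}\label{eq-fixed}
\sigma^kY-w=X_n\ \text{ on } S(\lambda^k\alpha_1,\lambda^k\beta_1).
\end{equation}
Thus the surroundings of the hole reproduce themselves under $k$
substitutions. This allows us to substitute without enlarging the hole.

Let $Y_0=X_n$. Let $Y_{j+1}$ be equal to $X_n$ on $B(0,\lambda^k\beta_1)$ and to
$\sigma^kY_j-w$ elsewhere. Every $Y_j$ equals $X_n$ on $B(0,\beta)$, so
\eqref{eq-fixed} applies to it, and $Y_{j+1}$ is obtained by gluing along the
shell in~\eqref{eq-fixed}. If $Y_j$ has a hole in $B(0,D_0)$, then by Fact~1 the
configuration $\sigma^kY_j-w$ has a hole in $B(0,\lambda^k(D_0+1))$. This ball
lies in the part that is replaced by $X_n$. By induction, every $Y_j$ has a hole
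in $B(0,D_0)$.

Put $w_0=0$, $w_{j+1}=A^kw_j+w$ and $Y_j'=Y_j+w_j$. Then
$|w_j|=O(\lambda^{jk})$, and $Y'_{j+1}=\sigma^kY_j'$ outside
$B(w_{j+1},\lambda^k\alpha_1)$. By Fact~3, all the configurations
$$
\sigma^{n-jk}Y'_j,\qquad 0\le j\le\lfloor n/k\rfloor,
$$
coincide outside one ball of radius $O(\lambda^n)=O(D)$ around the origin. The
first of them is $\sigma^nX_n$. By~\eqref{eq-back} it equals $X$ outside a ball
of radius $O(D)$. By Fact~1 the last one has a hole in a ball of radius
$R=\lambda^ND_0$. Theorem~\ref{th-shrink} is proved.

\appendix

\section{Appendix}

\subsection{The proof of Lemma~\ref{l-compact}}

(a) Cover $U$ by finitely many balls $B(p_j,b/2)$ with $p_j\in U$. Join $p_j$ to
$p_k$ if $|p_j-p_k|\le b$. This graph is connected, because $U$ is. A
configuration $X$ as in the statement has a point $x_j$ in each $B(p_j,b)$. If
$p_j$ and $p_k$ are joined, then $x_j$ and $x_k$ lie in $B(p_j,r_0)$, where $X$
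coincides with a member of $\Omega$. So $x_j-x_k$ belongs to a fixed finite set.
The same holds for $x-x_j$, where $x$ is any point of $X$ in $B(p_j,b/2)$. Hence
the points of $X$ in $U$, shifted by $-x_1$, belong to a fixed finite set.

(b) Otherwise there are configurations $X_n$ that are $r_0$-correct at all points
of $B(0,n)$ but are not $r$-correct at $0$. Shift each by at most $b$ so that it
has a point at the origin. By (a), for each ball the shifted configurations
have finitely many restrictions to it. A diagonal subsequence is eventually
constant on every ball. Its limit is $r_0$-correct everywhere and hence
belongs to $\Omega$. It coincides with some shifted $X_n$ on $B(0,r+b)$, a
contradiction.

\subsection{The proof of Lemma~\ref{l-walls}}

Let $\mathcal O$ be the ring of integers of $\F$. The pairs $(h,h^*)$,
$h\in\mathcal O$, form a lattice in $\R^2$ whose projections to both axes are
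dense.

(a) In a basis of $V$ the group $\Gamma\cap V$ is commensurable with
$\mathcal O^{\dim V}$. So the pairs $(x,x^*)$, $x\in\Gamma\cap V$, form a lattice in
the product of the two real spans, and its second projection is dense. The open
sets $\{(q,\eta):|x^*-\eta|<\eps\}$ therefore cover this product. Finitely many
of them cover a compact fundamental domain of the lattice. This gives $m$ for
the pairs $(q,\eta)$ in that domain, and by translation for all pairs.

(b) Let $G$ be a facet of the given direction. By (a) with $V=\F^d$, we can find
$x\in\Gamma$ within a bounded distance of $p$ such that $x^*+\aff G$ has its value
of $\ell$ in the given interval. The track $x+(\aff G)^*$ passes at a fixed
distance from $x$.

(c) For each $\ell$, the numbers $h$ for which $\{\ell=h\}$ is a wall have a common
denominator. So only finitely many of them have both $h$ and $h^*$ in given
bounded sets.

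\subsection{The proof of Lemma~\ref{l-local}}

A local equivalence changes $c$ only by an additive constant. So we may assume
that $P=M$. Let $c_0$ bound the distances from the origin to the hyperplanes
$(\aff G)^*$, over all facets $G$.

(a) Suppose that $(x,i)$, with $x\in B(p,r)$, belongs to exactly one of
$M(\gamma)$ and $M(\delta)$. Then the hyperplane of some facet of $x^*+W_i$
separates $\gamma$ from $\delta$. Its track passes within distance $c_0$ of $x$.
So any $c\ge c_0$ works.

(b) In each facet $G$ of each $W_i$ choose a relatively interior point $g$. Take
$\eps>0$ so small that $W_i\cap B(g,2\eps)$ is a half-ball in all cases.

We first show that $|\gamma-\delta|<\eps$ if $c$ is large. Fix a color $i$ and
suppose that $|\gamma-\delta|\ge\eps$. Then $(\gamma-W_i)\setminus(\delta-W_i)$
contains all points of $\gamma-W_i$ at distance less than $\eps$ from a vertex
that is extreme in the direction $\gamma-\delta$. So it contains a ball whose
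radius depends only on $\eps$ and $W_i$. By Lemma~\ref{l-walls}(a), for large $c$
some $x\in\Gamma\cap B(p,c)$ has $x^*$ in this ball. Then $(x,i)$ belongs to
$M(\gamma)$ but not to $M(\delta)$, a contradiction.

Now suppose that a wall $H=y^*+\aff G$ separates $\gamma$ from $\delta$ and that
$p\in H^*$. Here $y\in\Gamma$, and $G$ is a facet of some $W_i$. Let $\eta$ be the
point where the segment $[\gamma,\delta]$ meets $H$. Let $V\subset\F^d$ consist of
the vectors parallel to $H^*$. The vector $\eta-y^*-g$ lies in the real span of
$V^*$, and $p-y$ is within distance $c_0$ of the real span of $V$. By
Lemma~\ref{l-walls}(a), for large $c$ there is $x\in y+(\Gamma\cap V)$ with
$$
|x-p|\le c,\qquad |\eta-x^*-g|<\eps .
$$
Only finitely many spaces $V$ occur, so $c$ does not depend on $H$. We have
$H=x^*+\aff G$. Hence $\gamma-x^*$ and $\delta-x^*$ lie in $B(g,2\eps)$ on different
sides of $\aff G$. Exactly one of them belongs to $W_i$. So $M(\gamma)$ and
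$M(\delta)$ differ at $x$, a contradiction.

(c) If $c\ge b$, then the ball contains a point of $M(\delta)$. This point lies
both in $\Gamma$ and in $\Gamma+t$.

\subsection{The proof of Proposition~\ref{p-penrose}}

We first state the published results that we use. Let $\zeta$ be the fifth root
of unity with argument $2\pi/5$. Let $z\mapsto z^*$ be the automorphism of
$\Q(\zeta)$ that maps $\zeta$ to $\zeta^2$. The \emph{index} of
$\sum k_j\zeta^j\in\Z[\zeta]$ is $\sum k_j \bmod 5$. Let $V_1$ be the pentagon with
vertices $\zeta^j$, and let
$$
V_2=(1+\zeta)V_1,\qquad V_3=-V_2,\qquad V_4=-V_1 .
$$
De Bruijn \cite{dB} proved that for generic $\gamma$ the points $z\in\Z[\zeta]$ of
index $i\in\{1,2,3,4\}$ with $z^*-\gamma\in V_i$ are the vertices of a Penrose
tiling by rhombi. Every Penrose tiling by rhombi with the same edge vectors
coincides on each disc with a translate of one of these. Moreover, the vertex
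sets labeled by indices, the tilings by rhombi, and the tilings by kites and
darts are locally equivalent. See \cite{dB}, \cite[Section 10.3]{GS} and
\cite[Sections 6.2, 7.3]{BG}.

Let $\F=\Q(\sqrt5)$. Use the basis $1,\zeta$ in the physical plane and the basis
$1,\zeta^2$ in the internal plane. Then $z\mapsto z^*$ is the coordinatewise
conjugation of $\F^2$. Let $\omega=\zeta-\zeta^{-1}$. The elements of index $0$
form the ideal $\Gamma=(1-\zeta)\Z[\zeta]=\omega\Z[\zeta]$, and $\Gamma^*=\Gamma$ as
sets of complex numbers. Replace each vertex $z$ of index $i$ by the point
$z-i\in\Gamma$ with color $i$ (here $i$ is an integer). We obtain the
configuration $M(\gamma)$ for the polygons $W_i=i-V_i$. Hence the Penrose family
is quadratic.

The vertices of $V_i$ have index $i$, so the vertices of $W_i$ belong to
$\Gamma^*$. The sides of each $W_i$ have the five directions $\omega\zeta^j$. So
the walls are exactly the lines $g+\R\omega\zeta^j$ with $g\in\Gamma^*$.

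Let $j\not\equiv k\pmod 5$. The number $\zeta^{k-j}$ generates the ring $\Z[\zeta]$
and is a root of a monic quadratic polynomial over
$\mathcal O=\Z[\zeta+\zeta^{-1}]\subset\R$. Therefore
$$
\Gamma^*=\mathcal O\,\omega\zeta^j\oplus\mathcal O\,\omega\zeta^k .
$$
Given $g,g'\in\Gamma^*$, write $g'-g=h\omega\zeta^j+h'\omega\zeta^k$ with
$h,h'\in\mathcal O$. The walls $g+\R\omega\zeta^j$ and $g'+\R\omega\zeta^k$ meet at
the point $g+h\omega\zeta^j$, which belongs to $\Gamma^*$.

\subsection{The proof of Lemma~\ref{l-roots}}

Put the origin at the common point. The unit normals to the hyperplanes form a
root system. We use its basic properties \cite[Chapter 1]{H}. Take a point $v$,
on none of the hyperplanes, that lies in as many chosen sides as possible. Call
a root $\beta$ positive if $\langle\beta,v\rangle>0$. Call a positive root
\emph{wrong} if it is negative on the side chosen for its hyperplane. A simple
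root cannot be wrong. Indeed, the reflection in its hyperplane moves $v$ across
that hyperplane only, and so it would give a better point.

Suppose that wrong roots exist, and let $\beta$ be one with the least
$\langle\beta,v\rangle$. It is a non-negative combination of simple roots, so
$\langle\alpha,\beta\rangle>0$ for some simple root $\alpha$. Since
$\beta\ne\alpha$, the root $\beta'=\beta-2\langle\alpha,\beta\rangle\alpha$ is
positive. It is not wrong, by the choice of $\beta$. The roots
$\alpha,\beta',\beta$ are coplanar, so by assumption there is a point at which
$\alpha$ and $\beta'$ are positive and $\beta$ is negative. This is impossible,
because $\beta$ is a positive combination of $\alpha$ and $\beta'$. Hence $v$ lies
in all the chosen sides.

\end{document}
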